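# Determinisability and unambiguisability of min-plus automata are EXPSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is EXPSPACE-complete to decide whether a min-plus (tropical) automaton has an equivalent deterministic automaton, and likewise an equivalent unambiguous one. When such an automaton exists, doubly exponentially many states suffice, and this many are sometimes necessary. Determinisability was previously known to be PSPACE-hard and primitive recursive. Our proof is independent of the earlier decidability proofs. The results also apply to fuzzy automata over the product structure whose nonzero degrees are powers of 1/2.

## 1. Introduction

Ćirić, Ignjatović, Damljanović and Bašić [5] developed bisimulations in order to compare and simplify fuzzy automata. They note that bisimulations do not capture language equivalence, and that stronger reductions require determinisation. Over the product structure the obstacle is fundamental. The map $k\mapsto2^{-k}$ embeds the tropical semiring in it, and there equivalence is undecidable [11] and is not generated by chains of bisimulations [6]. For deterministic and unambiguous automata, equivalence is decidable. This leads to a central question about weighted automata: when can nondeterminism be removed, and at what cost?

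A *min-plus automaton* $\mathcal A$ has a finite state set $Q$, an initial row vector $\alpha$, a matrix $A_a$ for each letter $a$, and a final column vector $\beta$, all over $\mathbb Z\cup\{\infty\}$. Products are taken in the $(\min,+)$ semiring. The automaton computes $f(u)=\alpha A_u\beta$, the least weight of an accepting run on $u$.

It is *deterministic* if it has at most one initial state and at most one transition for each state and letter. It is *unambiguous* if each word has at most one accepting run. It is *determinisable* (*unambiguisable*) if some deterministic (unambiguous) automaton computes $f$.

### Previous results

Determinisability was shown decidable for unambiguous automata by Mohri [14], for finitely ambiguous automata by Klimann, Lombardy, Mairesse and Prieur [10], and for polynomially ambiguous automata by Kirsten and Lombardy [9].

The general problem was open for about thirty years, until Almagor, Arbel and Sheinvald proved it decidable and PSPACE-hard [1]. They then gave a primitive recursive upper bound [2], and reduced unambiguisability to determinisability [3]. Over a one-letter alphabet, determinisability is coNP-complete [4]. To our knowledge, no elementary upper bound and no lower bound beyond PSPACE were known in general.

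### New results

**Theorem A.** *Determinisability and unambiguisability of min-plus automata are EXPSPACE-complete. The upper bounds hold for weights written in binary. The lower bounds hold for a two-letter alphabet and finite weights in $\{0,1\}$.*

**Theorem B.** *Let $\mathcal A$ have $n\ge2$ states and finite weights of absolute value at most $W$, where $W\ge1$. If $\mathcal A$ is determinisable (unambiguisable), it has an equivalent deterministic (unambiguous) automaton with at most*
$$(2W)^{2^{O(n\log n)}}$$
*states. Conversely, for each $m\ge1$ there is a determinisable automaton with $2m+1$ states and finite weights in $\{-1,0,1\}$ for which every equivalent unambiguous automaton has at least $2^{2^{m-1}}$ states.*

Sections 2–4 prove a quantitative theorem about products of min-plus matrices. Section 5 derives the upper bounds, Section 6 proves the lower bounds, and Section 7 treats fuzzy automata.

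We use several earlier ideas. Characterisations by bounded gaps between runs appear in [7, 1, 3]. Measuring weights against a baseline run and pumping nested loops are central to [1]. Lemma 1 is a limitedness argument in the style of Hashiguchi [8] and Leung and Podolskiy [12]. The only results used without proof are Savitch's theorem and, in Section 6, the theorems of Lipton [13] and Rackoff [15].

## 2. The defect theorem

A *matrix graph of width $n$* is a finite directed multigraph in which each vertex $v$ has a nonempty set $Q_v$ of at most $n$ states, and each edge $e:v\to v'$ has a $Q_v\times Q_{v'}$ matrix $M_e$ over $\mathbb Z\cup\{\infty\}$.

For a path $w$, let $M_w$ be the product of its matrices, which is the identity if $w$ is empty. Let $\|w\|$ be the least entry of $M_w$. A *factor* is a contiguous subpath, possibly empty. Two paths are *parallel* if they have the same endpoints.

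A *run* $\sigma$ on $w$ chooses a state $\sigma(a)$ at each position $0\le a\le|w|$ so that all the corresponding matrix entries are finite. Its weight $\operatorname{wt}(\sigma)$ is their sum.

A *system* is a matrix graph in which every path has a run. In a system, define
$$\overline M_w=M_w-\|w\|,\qquad \operatorname{exc}(\sigma)=\operatorname{wt}(\sigma)-\|w\|,$$
$$\operatorname{def}(w)=\max\{\|yz\|-\|y\|-\|z\| : yz\text{ is a factor of }w\},\qquad \Delta=\sup_w\operatorname{def}(w).$$
We call $\operatorname{exc}$ the *excess* and $\operatorname{def}$ the *defect*. Always $\|yz\|\ge\|y\|+\|z\|$. We use three elementary facts.

- **(F1)** The excess of a concatenation of runs is at most the sum of their excesses.
- **(F2)** If $\operatorname{def}(w)\le d$, a run $\sigma$ on $w$ has excess at most $\operatorname{exc}(\sigma)+2d$ on every factor.
- **(F3)** If some run on $w$ has excess at most $c$ on every factor, then $\operatorname{def}(w)\le2c$.

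Fact (F1) follows from superadditivity. For (F2), write $w=uyz$ and use $\|w\|\le\|u\|+\|y\|+\|z\|+2d$. For (F3), bound $\|yz\|$ by the weight of the given run on $yz$.

Fix a system of width $n$ with vertex set $V$, whose edge matrices have finite entries of absolute value at most $W$. Put
$$x_0=\max(|V|,W,8n),\qquad E=16n^3 .$$

**Theorem C (defect theorem).** *If $\Delta<\infty$, then $\Delta\le x_0^{E^{5n}}$.*

We assume $\Delta<\infty$ until the end of Section 4. The unknown value of $\Delta$ will determine only how often we pump. It will not enter any of the bounds.

## 3. Pumping

The first lemma makes all large entries as large as we like.

**Lemma 1.** *Consider a matrix graph of width $n$ with at most $N$ vertices and finite entries in $\{0,\dots,b\}$. Put $H=8^{n^2}N$ and $\Lambda=b(5nH)^{n+1}$. For every path $w$ and integer $L\ge0$ there is a parallel path $w'$ such that, for all $p,q$,*
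$$M_{w'}(p,q)=0\Rightarrow M_w(p,q)=0,\qquad M_{w'}(p,q)\le L\Rightarrow M_w(p,q)\le\Lambda .$$

*Proof.* Fix $L$. Call a parallel path $w'$ a *$c$-replacement* of $w$ if both implications hold with $c$ in place of $\Lambda$. Two runs *meet* if they have the same state at some position. Let $r(w)\le n$ be the largest number of zero-weight runs on $w$ no two of which meet.

Put $\Lambda_{n+1}=0$ and $\Lambda_k=2(n+1)H(\Lambda_{k+1}+b)$, so that $\Lambda_0\le\Lambda$. We prove by downward induction on $k$ that every path with $r(w)\ge k$ has a $\Lambda_k$-replacement. The case $k=n+1$ is vacuous.

Let $\rho_1,\dots,\rho_k$ be zero-weight runs on $w$ no two of which meet. Repeatedly cut off the shortest nonempty prefix with $r\le k$, and call it a *piece*. The final remainder is empty or has $r\ge k+1$. The same holds for each piece with its last edge removed. So each piece $u$, and the remainder, has a $c$-replacement $u'$, where $c=\Lambda_{k+1}+b$. Moreover, every zero-weight run on a piece meets some $\rho_j$.

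Group the pieces into *windows* of $H$ consecutive pieces. This leaves a *tail* consisting of fewer than $H$ pieces and the remainder. For a window $u_1\cdots u_H$, define relations
$$Z_t=\{(p,q):M_{u_t}(p,q)=0\},\qquad C_t=\{(p,q):M_{u_t}(p,q)\le c\}.$$
To each boundary $s\in\{0,\dots,H\}$ attach its vertex and the three relations
$$Z_1\cdots Z_s,\qquad C_1\cdots C_s,\qquad C_{s+1}\cdots C_H .$$
Two boundaries $s<t$ receive the same data. Replace the window by
$$u'_1\cdots u'_s\,(u'_{s+1}\cdots u'_t)^{L+1}\,u'_{t+1}\cdots u'_H .$$
Since $Z_1\cdots Z_s=Z_1\cdots Z_t$, the endpoints of any zero-weight run on this path lie in $Z_1\cdots Z_H$.

Now take a run on this path from $p$ to $q$ of weight at most $L$. It has weight zero on some copy of the loop, say from $p'$ to $q'$. The equalities between the $C$-products give
$$(p,p')\in C_1\cdots C_s,\qquad (p',q')\in Z_{s+1}\cdots Z_t,\qquad (q',q)\in C_{t+1}\cdots C_H .$$
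Hence the original window has a run from $p$ to $q$ that has weight at most $Hc$ and meets some $\rho_j$.

Obtain $w'$ by treating every window in this way and replacing each part of the tail by its $c$-replacement. The first implication holds. Suppose $M_{w'}(p,q)\le L$. Then $w$ has a run $\sigma$ from $p$ to $q$ that weighs at most $Hc$ on each window and on the tail, and meets some $\rho_j$ in each window.

Follow $\sigma$ until it first meets some $\rho_j$. Follow that $\rho_j$ until its last meeting with $\sigma$, then resume $\sigma$ and repeat. Each $\rho_j$ is used at most once, so at most $k+1$ portions of $\sigma$ remain. No portion has a meeting in its interior, so each lies within two consecutive windows, counting the tail as a window. The resulting run has weight at most $2(k+1)Hc\le\Lambda_k$. ∎

We return to the fixed system, whose weights may be negative.

**Lemma 2 (sharpening).** *Let $x\ge x_0$ be an integer and let $\operatorname{def}(w)\le x$. There is a parallel path $w'$ such that, for all $p,q$:*

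- **(S1)** $\min(\overline M_{w'}(p,q),x)=\min(\overline M_w(p,q),x)$;
- **(S2)** *if $\overline M_{w'}(p,q)\le2\Delta$, then $\overline M_w(p,q)\le x^E$.*

We call $w'$ an *$x$-sharpening* of $w$.

*Proof.* Let $w=e_1\cdots e_m$ have vertices $v_0,\dots,v_m$. Let $g_1,\dots,g_m$ be the successive weights along a minimum-weight run on $w$. For $q\in Q_{v_i}$, define
$$\pi_i(q)=\min_{0\le j\le i}\ \min_p\ \bigl(M_{e_{j+1}\cdots e_i}(p,q)-g_{j+1}-\dots-g_i\bigr).$$
Then $\pi_0=0$, and $-2x\le\pi_i\le0$ by (F2). The matrices
$$R_i(p,q)=\pi_{i-1}(p)+M_{e_i}(p,q)-g_i-\pi_i(q)$$
have their finite entries in $\{0,\dots,4x\}$. Let $P_i=\min(R_1\cdots R_i,3x)$, taken entrywise. Nonnegativity gives $P_i=\min(P_{i-1}R_i,3x)$.

Form a matrix graph whose vertices are the distinct triples $(v_i,\pi_i,P_i)$. For each $i$, it has an edge with matrix $R_i$ from triple $i-1$ to triple $i$. The number of vertices is at most
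$$x(2x+1)^n(3x+1)^{n^2}\le x^{5n^2}.$$
Apply Lemma 1 to the path with product $R=R_1\cdots R_m$, taking $L=2\Delta+2x$. Here
$$\Lambda\le4x\cdot x^{7n^2(n+1)}\le x^E .$$
Let $R'$ be the product along the resulting path, and let $w'$ be the projection of that path to the original system. The potentials $\pi_i$ telescope, so for some constant $g'$,
$$\overline M_w(p,q)=R(p,q)+\pi_m(q),\qquad M_{w'}(p,q)-g'=R'(p,q)+\pi_m(q).$$

Both paths end at the same triple, so $\min(R',3x)=P_m=\min(R,3x)$. Since $\pi_m\ge-2x$, we get $\min(M_{w'}-g',x)=\min(\overline M_w,x)$. In particular $g'=\|w'\|$, and (S1) follows.

If $\overline M_{w'}(p,q)\le2\Delta$, then $R'(p,q)\le L$. Hence $\overline M_w(p,q)\le R(p,q)\le x^E$, which is (S2). ∎

By (F2), a minimum-weight run on any path has excess at most $2\Delta$ on every factor. So whenever such a run crosses a sharpening, (S2) applies to its entry and exit states.

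**Lemma 3 (concatenation).** *Let $x\ge x_0$. If $w=w_1\cdots w_r$ and each $w_i$ has defect at most $x$, then $\operatorname{def}(w)\le(r+1)x^E$.*

*Proof.* Let $yz$ be a factor of $w$. Cut it at the boundaries of the $w_i$ and between $y$ and $z$. This gives at most $r+1$ parts $y_i$, each of defect at most $x$. Take a minimum-weight run on the concatenation of their $x$-sharpenings. By (S2), its boundary states satisfy $\overline M_{y_i}(p_{i-1},p_i)\le x^E$. Therefore
$$\|yz\|\le\sum_i\|y_i\|+(r+1)x^E\le\|y\|+\|z\|+(r+1)x^E.\qquad∎$$

## 4. Proof of the defect theorem

The bound in Lemma 3 grows with the number of factors. We remove this dependence by an induction with only $n$ steps.

A run is a *geodesic* if it has least weight among the runs on its path with the same first and last states. Restrictions of geodesics to factors are geodesics.

Let $\rho,\sigma$ be runs on $w$. An *$x$-link from $\rho$ to $\sigma$* is a run of excess at most $x$, on the factor between some positions $a\le a'$, that starts in $\rho(a)$ and ends in $\sigma(a')$.

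An *$x$-chain of length $k$* on $w$ is a list of geodesics $\rho_1,\dots,\rho_k$ on $w$ with no $x$-link from $\rho_j$ to $\rho_i$ whenever $i<j$.

A chain remains a chain when we restrict it to a factor or decrease $x$. Runs that meet have $0$-links in both directions, so every chain has length at most $n$. Every path has chains of length $1$.

**Proposition 4.** *Let $x\ge x_0$ be an integer, let $1\le k\le n$, and put $x'=x^{E^5}$. Suppose every path with an $x$-chain of length $k+1$ has defect at most $x$. Then every path with an $x'$-chain of length $k$ has defect at most $x'$.*

The hypothesis is vacuous for $k=n$. Starting from $x_0$ and applying the proposition for $k=n,\dots,1$ therefore proves Theorem C.

*Proof.* We will cut the path into a bounded number of parts. On each long part, one member of the chain will be nearly optimal on every factor. Set
$$d=3x^E,\quad b=9d^E,\quad N=b^{4n},\quad K=nNb,\quad\theta=K^E,\quad\theta'=\theta+2d+x .$$
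We have $b\le x^{2E^2}$, and both $4K$ and $4N+1$ are at most $b^{6n}$. Hence
$$2\theta'\le(4N+1)(4K)^E\le x^{24nE^3}\le x'.\tag{1}$$
Let $\rho_1,\dots,\rho_k$ be an $x'$-chain on $w$.

**Step 1: pieces.** Repeatedly cut off from $w$ the shortest nonempty prefix that has no $x$-chain of length $k+1$. This gives *pieces* $u_1,\dots,u_m$ and a remainder. The remainder, and each piece with its last edge removed, is empty or has such a chain. So it has defect at most $x$. By Lemma 3, each piece has defect at most $d$.

We claim:

$(*)$ *For every geodesic $\sigma$ on a piece, there are $1\le i\le j\le k$ such that the piece contains an $x$-link from $\rho_j$ to $\sigma$ and an $x$-link from $\sigma$ to $\rho_i$.*

Let $j$ be the largest index with such a link to $\sigma$, or $0$ if there is none. Let $i$ be the smallest index with such a link from $\sigma$, or $k+1$ if there is none. If $j<i$, inserting $\sigma$ after the first $j$ runs gives an $x$-chain of length $k+1$ on the piece. This is impossible, so $(*)$ holds.

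**Step 2: labels.** Let boundary $t$ be the position after $u_1\cdots u_t$, and let $v_t$ be its vertex. For $q\in Q_{v_t}$, let $\lambda_t(q)$ be the largest $j$ for which some factor of $w$ ending at boundary $t$ has a run of excess at most $\theta'$ that starts on $\rho_j$ and ends in $q$. Put $\lambda_t(q)=0$ if there is no such $j$.

Call $(p,q)$ a *cheap step* of $u_t$ if $\overline M_{u_t}(p,q)\le\theta$. Let $\sigma$ be a geodesic realising a cheap step, and take $i,j$ from $(*)$. Then
$$\lambda_{t-1}(p)\le i\le j\le\lambda_t(q).\tag{2}$$

To see this, note that $\sigma$ has excess at most $\theta+2d$ on each factor of $u_t$. The link from $\rho_j$, followed by the rest of $\sigma$, therefore has excess at most $\theta'$. This proves the last inequality.

For the first inequality, suppose $\ell=\lambda_{t-1}(p)>0$. Follow a run witnessing this value, then $\sigma$, then the link to $\rho_i$. This is a $2\theta'$-link from $\rho_\ell$ to $\rho_i$. By (1) and the definition of a chain, $\ell\le i$.

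Call a cheap step a *$j$-step* if both of its labels equal $j$. By (2), we then have $j\ge1$, and any geodesic realising the step has $x$-links both from and to $\rho_j$ within the piece.

**Step 3: comparison with the chain.** Let $\varepsilon_j(t)$ be the excess of $\rho_j$ on $u_t$. Call $u_t$ *$j$-good* if $\varepsilon_j(t)\le b$.

A *$j$-sequence* through $u_s,\dots,u_t$ is a list of states $p_{s-1},\dots,p_t$ in which each $(p_{r-1},p_r)$ is a $j$-step of $u_r$. Its *relative weight* is
$$\sum_{r=s}^t\bigl(\overline M_{u_r}(p_{r-1},p_r)-\varepsilon_j(r)\bigr).$$
We prove two statements.

**(a)** If a $j$-sequence through three consecutive pieces uses only entries of $\overline M$ that are at most $d^E$, then the middle piece is $j$-good.

**(b)** A $j$-sequence through $j$-good pieces has relative weight at least $-3b$.

Statement (b) is clear for a single piece. So let $s<t$, and realise the sequence by a run $\sigma$ that is a geodesic on each piece. Take an $x$-link from $\rho_j$ to $\sigma$ in $u_s$, ending at position $a$. Take an $x$-link from $\sigma$ to $\rho_j$ in $u_t$, starting at position $a'$.

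These links and $\sigma|_{[a,a']}$ form a detour from the geodesic $\rho_j$. Each link weighs at most $x$ more than $\rho_j$ does on the same factor. Therefore
$$\operatorname{wt}(\rho_j|_{[a,a']})\le\operatorname{wt}(\sigma|_{[a,a']})+2x.\tag{3}$$

In case (a), $\sigma$ has excess at most $d^E$ on the middle piece, and at most $d^E+2d$ on each of the two partial pieces in $[a,a']$. By (3), the excess of $\rho_j$ on the middle piece is at most $3d^E+4d+2x\le b$.

In case (b), $\rho_j$ has excess at most $b+2d$ on each of the two partial pieces outside $[a,a']$. By (3), the relative weight is at least $-2x-2(b+2d)\ge-3b$.

**Step 4: types.** For $q\in Q_{v_t}$ and $j=\lambda_t(q)$, let $\pi_t(q)$ be the least relative weight of a $j$-sequence through $j$-good pieces that ends in $q$ at boundary $t$. We include the sequence with no steps, which has weight $0$. By (b), $-3b\le\pi_t(q)\le0$.

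Extending a sequence by one step shows that every $j$-step $(p,q)$ of a $j$-good piece $u_t$ satisfies
$$\overline M_{u_t}(p,q)\ge\varepsilon_j(t)+\pi_t(q)-\pi_{t-1}(p).\tag{4}$$
The right side is at most $4b\le K$. So by (S1), inequality (4) still holds when the matrix on the left is that of a $K$-sharpening of $u_t$.

The *type* of boundary $t$ is $(v_t,\lambda_t,\pi_t)$. The number of types is at most
$$|V|(n+1)^n(3b+1)^n\le N.$$
Start at boundary $0$, move to the last boundary of the same type, cross one piece if any remains, and repeat. This divides $u_1\cdots u_m$ into at most $N$ *loops*, separated by single pieces. Each loop is a possibly empty sequence of pieces whose first and last boundaries have the same type.

Fix a loop with at least three pieces. Its *interior* consists of all its pieces except the first and last. Let $\Gamma$ be the multigraph whose vertices are the types in the loop, with one edge for each piece. The loop is a closed walk $\gamma_0$ through all edges of $\Gamma$.

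A *short cycle* is a closed walk $u_{r_1},\dots,u_{r_\ell}$ of interior edges of $\Gamma$, with $\ell\le nN$, together with a choice of states $p_0,\dots,p_\ell$ at its boundaries such that $p_\ell=p_0$.

**Step 5: one member of the chain is best on all short cycles.** We claim that there is an index $j$ such that all interior pieces are $j$-good and every short cycle satisfies
$$\sum_{i=1}^{\ell}\overline M_{u_{r_i}}(p_{i-1},p_i)\ \ge\ \sum_{i=1}^{\ell}\varepsilon_j(r_i).\tag{5}$$

Choose an integer $\nu>2\Delta+3b$. For each closed walk $\gamma$ of at most $nN$ interior edges, insert $\gamma^\nu$ into $\gamma_0$ at a visit to its base vertex. Call the resulting closed walk $\gamma_1$.

Fix a $d$-sharpening and a $K$-sharpening of every piece. Let $X$ be the path of the system obtained from $\gamma_0$ by using the $d$-sharpenings. Let $Y$ be the path obtained from $\gamma_1$ by using the $K$-sharpenings. Take a minimum-weight run $\sigma$ on $(XY)^{k+1}$.

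By (S2), the entry and exit states of $\sigma$ on each sharpened piece form a cheap step of the original piece. Consecutive pieces agree on the type of their common boundary. So the labels of the boundary states of $\sigma$ are well defined, and by (2) they never decrease. They lie in $\{0,\dots,k\}$, so they have a constant value $j$ on some copy of $XY$.

On that copy of $X$, the pieces occur in their original order. The boundary states of $\sigma$ form a $j$-sequence whose entries are at most $d^E$, by (S2). By (a), every interior piece is $j$-good.

Suppose a short cycle, with underlying walk $\gamma$, violates (5). Let $\eta$ be the right side of (5), so that $\eta\le nNb=K$. The entries on the left side are nonnegative and sum to at most $\eta-1$. They are therefore less than $K$, and by (S1) they are unchanged by $K$-sharpening.

Consider the factor corresponding to $\gamma^\nu$ in the chosen copy of $Y$. Let $S$ be the sum of $\|u'\|$ over its sharpened pieces $u'$, counted with multiplicity. Repeating the short cycle gives a run on this factor of weight at most
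$$S+\nu(\eta-1).$$
On the other hand, $\sigma$ uses only $j$-steps of $j$-good pieces there. The potentials depend only on types, so summing (4) shows that its weight on this factor is at least
$$S+\nu\eta-3b.$$
Thus $\sigma$ has excess at least $\nu-3b>2\Delta$ on a factor. This contradicts (F2) and proves the claim.

**Step 6: conclusion.** Any run on consecutive interior pieces gives a walk on pairs (type, state). There are at most $nN$ such pairs, so the walk decomposes into short cycles and fewer than $nN$ further steps.

Compare its weight with that of $\rho_j$. By (5), it gains nothing on the cycles. Since the pieces are $j$-good, it gains at most $b$ on each further step. Hence $\rho_j$ has excess at most $nNb=K$ on every sequence of consecutive interior pieces.

By (F1) and (F2), $\rho_j$ has excess at most $K+2(b+2d)\le2K$ on every factor of the interior. By (F3), the interior has defect at most $4K$.

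So $w$ is a concatenation of at most $4N$ paths of defect at most $4K$: the interiors, the other pieces of the loops, the separating pieces, and the remainder. Lemma 3 and (1) give
$$\operatorname{def}(w)\le(4N+1)(4K)^E\le x'.\qquad∎$$

## 5. The upper bounds

Let $\mathcal A$ have $n$ states and compute $f$. We may assume that $f$ is not identically $\infty$ and that every state lies on an accepting run. Let $S(u)$ be the set of states where $\alpha A_u$ is finite, and let $T(z)$ be the set where $A_z\beta$ is finite.

We define two matrix graphs. Each has inner vertices, as well as a source and a sink with one state each.

- In $\mathcal G_{\rm det}$, the inner vertices are the nonempty sets $S(u)$, each being its own state set. There is an $a$-edge from $S(u)$ to $S(ua)$ when the latter is nonempty. The source has an edge to $S(\epsilon)$. The vertex $S(u)$ has an edge to the sink if $f(u)<\infty$.
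- In $\mathcal G_{\rm un}$, the inner vertices are the pairs $(S(u),T(z))$ with $f(uz)<\infty$, with state set $S(u)\cap T(z)$. There is an $a$-edge from $(S(u),T(az))$ to $(S(ua),T(z))$ when $f(uaz)<\infty$. The source has an edge to each vertex with first component $S(\epsilon)$. Each vertex with second component $T(\epsilon)$ has an edge to the sink.

There is at most one $a$-edge from one vertex to another. The $a$-edges, source edges and sink edges carry the corresponding restrictions of $A_a$, $\alpha$ and $\beta$.

In both graphs, source-to-sink paths correspond bijectively to words $u$ with $f(u)<\infty$. The runs on such a path are the accepting runs of $\mathcal A$ on $u$. Every path extends to a source-to-sink path. So both graphs are systems of width $n$ with at most $4^n+2$ vertices.

### The truncated subset construction

For either system and an integer $B\ge0$, define an automaton $\mathcal A_B$. Its states are the pairs $(v,\xi)$, where $v$ is an inner vertex and $\xi\in\{0,\dots,B,\infty\}^{Q_v}$ has minimum $0$.

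To follow an edge $e$, compute $\xi M_e$. If all entries are $\infty$, there is no transition. Otherwise, output the least entry as the weight, subtract it from the vector, and replace entries above $B$ by $\infty$. Source edges, applied to the vector $(0)$, give the initial states and weights. Sink edges give the final weights.

The automaton $\mathcal A_B$ is deterministic for $\mathcal G_{\rm det}$ and unambiguous for $\mathcal G_{\rm un}$. Every finite stored entry, added to the weight output so far, is the weight of an actual run. Hence $\mathcal A_B(u)\ge f(u)$. Moreover:

**(G)** If a minimum-weight run on the path of $u$ has excess at most $B$ on every prefix, then $\mathcal A_B(u)=f(u)$.

Indeed, by induction along the path, the entry for that run's current state is exact and is never discarded.

**Lemma 5.** *If $\mathcal A$ has an equivalent deterministic (unambiguous) automaton, even one with real weights, then $\mathcal G_{\rm det}$ ($\mathcal G_{\rm un}$) has $\Delta<\infty$. Conversely, for either system, $\mathcal A_B$ computes $f$ whenever $B\ge2\Delta$.*

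*Proof.* The converse follows from (F2) and (G).

Let $\mathcal D$ be the equivalent automaton. Below, $O(1)$ denotes a quantity bounded in terms of $\mathcal A$ and $\mathcal D$ only. Consider a source-to-sink path labelled $uyz$, and a factor $w$ of it labelled $y$. We show that $\|w\|$ equals, up to $O(1)$, the weight on $y$ of the accepting run of $\mathcal D$ on $uyz$. That weight is additive, so this bounds the defect. Source edges have only finite entries and change $\|w\|$ by at most $W$, so we may ignore them.

*Deterministic case.* Let $g(u)$ be the least entry of $\alpha A_u$. When $S(u)\ne\emptyset$, let $r(u)$ and $\omega(u)$ be the state and weight reached by $\mathcal D$ on $u$. Each state of $\mathcal A$ has an accepting continuation of length less than $n$. Hence
$$g(u)=\min_{|z'|<n}f(uz')+O(1)=\omega(u)+O(1).$$
Also $f(u)=\omega(u)+O(1)$ whenever $f(u)$ is finite.

Fix a representative word $\hat u$ for each of the finitely many pairs $(S(u),r(u))$. Up to $O(1)$, the value $\|w\|$ equals $f(\hat uy)$ if $w$ ends at the sink, and $g(\hat uy)$ otherwise. In both cases,
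$$\|w\|=\omega(\hat uy)+O(1)=\omega(uy)-\omega(u)+O(1).$$

*Unambiguous case.* Here sink edges also have only finite entries and may be ignored. Let the accepting run of $\mathcal D$ read $y$ from state $r$ to state $r'$.

Choose $\hat u$, depending only on $(S(u),r)$, such that $S(\hat u)=S(u)$ and $\mathcal D$ can reach $r$ on $\hat u$. Choose $\hat z$, depending only on $(T(z),r')$, such that $T(\hat z)=T(z)$ and $\mathcal D$ accepts $\hat z$ from $r'$.

Evaluating in $\mathcal A$ gives $f(\hat uy\hat z)=\|w\|+O(1)$. By unambiguity, the same value is the weight of the given run of $\mathcal D$ on $y$, up to $O(1)$. ∎

### Size and complexity

Take
$$B=2\max(4^n+2,W,8n)^{E^{5n}}=(2W)^{2^{O(n\log n)}}.$$
By Theorem C and Lemma 5, $\mathcal A$ is determinisable (unambiguisable) if and only if the corresponding $\mathcal A_B$ computes $f$. This automaton has at most $4^n(B+2)^n$ states, which proves the upper bound in Theorem B.

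The two systems can be constructed in exponential time. A state of $\mathcal A_B$ has an exponentially long description, and its transitions can be computed in exponential space. The automaton fails to compute $f$ exactly when one of the following holds.

1. The stored vector becomes identically $\infty$ along some source-to-sink path.
2. The product of $\mathcal A$ and $\mathcal A_B$, with the weights of $\mathcal A_B$ subtracted, has an accepting run of negative weight.

The first condition is a reachability question on states of exponential description length.

For the second, let $Z$ bound both the number of states and the absolute weights of the product. If there is a negative accepting run, there is one of length $O(Z^3)$. Indeed, if no negative cycle lies on an accepting run, we can delete all cycles. Otherwise, take an accepting run of length at most $2Z$ through a state of a simple negative cycle, and insert $O(Z^2)$ copies of that cycle.

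Since $\log Z$ is exponential in the input size, either witness can be guessed step by step in exponential space. Savitch's theorem gives the upper bounds in Theorem A.

## 6. The lower bounds

An instance of *coverability* consists of a set $\mathcal T\subseteq\{-1,0,1\}^d$ and vectors $\iota,\tau\in\{0,1\}^d$. A *covering sequence* is a sequence $t_1,\dots,t_r$ in $\mathcal T$ such that every partial sum $\iota+t_1+\dots+t_s$ is nonnegative and the full sum is at least $\tau$.

Deciding whether a covering sequence exists is EXPSPACE-hard (Lipton [13]). This normal form is obtained from counter programs without zero tests by subdividing self-loops and giving each control state its own coordinate. If a covering sequence exists, there is one of length $2^{2^{O(d\log d)}}$ (Rackoff [15]).

Put $L_0=1$ and $L_{i+1}=L_i(L_i+1)$, so that $L_m\ge2^{2^{m-1}}$ for $m\ge1$. Choose $m$, polynomial in $d$, such that $L_m$ exceeds Rackoff's bound.

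### The construction

We describe the automaton by its action on the vector $\alpha A_u$, and call its states *registers*. They are
$$h,\quad z,\quad y_0,\dots,y_m,\quad c_0,\dots,c_{m-1},\quad x_1,\dots,x_d .$$
The $c_i$ and $x_j$ are *counters*. The counter $c_i$ has level $i$, and each $x_j$ has level $m$. The letters are $a_i$ of level $i$ for $0\le i<m$, the vectors $t\in\mathcal T$ of level $m$, and $\#$ of level $m+1$.

Initially $h=z=0$, $y_i=1$, $c_i=\infty$ and $x_j=\iota(j)$. A letter of level $\ell$ executes three stages.

1. Depending on the letter:
   - for $a_i$, set $c_i\leftarrow\min(c_i,y_i)-1$;
   - for $t$, set $x_j\leftarrow\min(x_j,y_m)+t(j)$ for all $j$;
   - for $\#$, set $x_j\leftarrow x_j-\tau(j)$ for all $j$, and $z\leftarrow z-1$.
2. Set $h$ to the minimum of $h$ and all counters.
3. Set $y_i\leftarrow h+1$ for $i\le\ell$, and $y_i\leftarrow y_i+1$ for $i>\ell$. Set $c_i\leftarrow\infty$ for $i<\ell$. If the letter is $\#$, set $x_j\leftarrow h+\iota(j)$ for all $j$.

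The output is $f=\min(h,z)$. Every assignment is min-plus linear, so each letter acts by a matrix. Its finite entries lie in $\{-1,0,1,2\}$.

The register $h$ never increases. It drops when a counter is pushed below it. The registers $y_i$ and $c_i$ form a clock that squares its range at each level, in the spirit of Lipton's construction. Define words
$$U_0=\epsilon,\qquad U_{i+1}=(U_ia_i)^{L_i}U_i,$$
so that $|U_i|=L_i-1$.

**Lemma 6.** *Let $i\le m$. Suppose $h$ is finite, and $y_j=h+1$ and $c_j=\infty$ for all $j<i$. (These equalities hold initially and after any letter of level at least $i$.)*

1. *A word over $a_0,\dots,a_{i-1}$ that leaves $h$ unchanged has length at most $L_i-1$.*
2. *If all counters are at least $h$, then $U_i$ leaves $h$ unchanged.*

*Proof.* We use induction on $i$. The case $i=0$ is trivial. For $i+1$, write a word that leaves $h$ unchanged as $u_0a_iu_1\cdots a_iu_s$, where the $u_r$ use lower letters. By induction, $|u_r|\le L_i-1$ for all $r$.

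The first $a_i$ therefore finds $y_i\le h+L_i$, and after the $s$-th we have $c_i\le h+L_i-s$. So $s\le L_i$, and the length is at most $(L_i+1)L_i-1$.

In $U_{i+1}$, each copy of $U_i$ leaves $h$ unchanged by induction, and each $a_i$ finds $y_i=h+L_i$. After the $s$-th $a_i$ we have $c_i=h+L_i-s\ge h$. So $h$ never changes. ∎

**Lemma 7.** *If there is a covering sequence, the automaton is not unambiguisable.*

*Proof.* Take a covering sequence of length $r\le L_m$, and put
$$G=U_mt_1U_mt_2\cdots U_mt_r\#.$$
By Lemma 6 and induction on $s$, the letter $t_s$ finds $h=0$, $y_m=L_m$, and
$$(x_1,\dots,x_d)=\iota+t_1+\dots+t_{s-1}.$$
These entries are at most $L_m$, so taking the minimum with $y_m$ has no effect. Thus $G$ restores the initial values, except that $z$ drops by one. From such a configuration, $a_0^{q+1}$ lowers $h$ by $q$. Hence
$$f(G^pa_0^{q+1})=-\max(p,q).$$

Suppose an unambiguous automaton computes $f$, and take $p=q$ larger than its number of states. The accepting run has a cycle on some $G^k$ within $G^p$, and a cycle on some $a_0^l$ within the suffix, with $k,l\ge1$. Repeating each cycle separately shows that their weights are $-k$ and $-l$. Repeating both gives the value $-p-k-l$, whereas $f$ gives $-p-\max(k,l)$. This is a contradiction. ∎

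**Lemma 8.** *If there is no covering sequence, the automaton is determinisable. This holds for every $m\ge1$.*

*Proof.* Write $H(u)=A_u(h,h)$, let $\|A_u\|$ be the least entry of $A_u$, and put $C=L_m+3$. We show that every word $u$ satisfies
$$H(u)\le\|A_u\|+C.\tag{6}$$

This suffices. An optimal accepting run on $uu'$ has, after $u$, weight at most
$$f(uu')-\|A_{u'}\|\le H(u)+H(u')-\|A_{u'}\|\le\|A_u\|+2C.$$
Initial weights are nonnegative, so every run on $u$ from an initial state weighs at least $\|A_u\|$. Hence, after useless states are removed, (G) applies to $\mathcal G_{\rm det}$ with $B=2C$.

To prove (6), consider the *reference execution*, which starts with $h=0$ and all other registers equal to $\infty$. Its value of $h$ after $u$ is $H(u)\le0$.

*Runs in $z$.* The register $z$ interacts with no other register, and its run has weight $-|u|_\#$. In the reference execution, $h$ strictly decreases between the end of one $\#$ and the end of the next.

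To see this, suppose $h$ stays constant. The vector $(x_j-h)_j$ starts at $\iota$ and is always at most $\iota$ plus the sum of the vectors read. Stage 2 shows that it stays nonnegative, even after $\tau$ is subtracted. So the vectors read form a covering sequence, which is impossible. Therefore $H(u)\le1-|u|_\#$.

*Other runs.* If all registers start at $0$, then $h$ is always at most every register other than $z$. So it remains to compare $H(u)$ with runs that end in $h$ and start in a register other than $h$ and $z$.

View such a run as a token moved by the assignments. Let $\omega$ be its weight when it first enters $h$, and let $u_0$ be the prefix of $u$ ending with the letter during which this happens. It suffices to prove $H(u_0)\le\omega+C$, since a run from $h$ can copy the token's moves from then on.

Before entering $h$, the token stays at a single level $i$. It may begin in $y_i$, and it then occupies one counter $\kappa$ of level $i$. Letters of higher level overwrite these registers, so only the last letter of $u_0$ can have level above $i$.

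Let $e_1,\dots,e_s$ be the occurrences of level-$i$ letters in $u_0$. After stage 1 of $e_r$, the token is in $\kappa$ and has weight at least $-r$. Allowing for a final $\#$, we have $\omega\ge-s-1$. Let $H_r$ be the reference value of $h$ after $e_r$.

If $H_1>\dots>H_s$, which includes the cases $s\le1$, then $H(u_0)\le1-s\le\omega+2$.

Otherwise, take the first $r$ with $H_{r+1}=H_r$. Then $H_r\le1-r$. By Lemma 6, at most $L_i-1$ letters lie between $e_r$ and $e_{r+1}$. So $e_{r+1}$ finds $y_i\le H_r+L_i$ in the reference execution. After its stage 1, the reference value of $\kappa$ is at most
$$H_r+L_i+1\le L_i+2-r.$$
At that moment the token is in $\kappa$ with weight at least $-r-1$. Copying its remaining moves gives $H(u_0)\le\omega+L_i+3$. This proves (6). ∎

### Hardness in Theorem A

By Lemmas 7 and 8, non-coverability reduces in polynomial time to both problems. EXPSPACE is closed under complement, so both are EXPSPACE-hard.

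To restrict the alphabet and weights, encode the letters by binary words of a common length at least $3$. Replace each transition of weight $c$ by a fresh path that reads the code of its letter and has weights in $\{0,1\}$ summing to $c+1$. The new automaton maps the code of $u$ to $f(u)+|u|$, and all other words to $\infty$.

This preserves both properties. In one direction, an automaton buffers the current code word. In the other, we compose transitions along code words and subtract $1$. Theorem A follows. ∎

### The lower bound in Theorem B

Keep only the letters $a_0,\dots,a_{m-1}$ and the $2m+1$ registers $h,y_0,\dots,y_{m-1},c_0,\dots,c_{m-1}$, with output $h$. All finite weights lie in $\{-1,0,1\}$. The resulting function is the restriction to these letters of the function for any non-coverable instance. So the automaton is determinisable by Lemma 8.

We have $f\le0$ everywhere. By Lemma 6, $f(U_m)=0$, and $f(u)<0$ whenever $|u|\ge L_m$.

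If an equivalent unambiguous automaton had fewer than $L_m$ states, its accepting run on $U_m$ would contain a cycle. Repeating the cycle shows that its weight is negative. Deleting it then gives a word of positive value, which is impossible. So at least $L_m\ge2^{2^{m-1}}$ states are needed. ∎

## 7. Fuzzy automata

A fuzzy automaton over the product structure is a weighted automaton over $([0,1],\max,\cdot)$; see [5]. Call it *sequential* if it has at most one initial state of nonzero degree and at most one nonzero transition for each state and letter. This is more general than the crisp-deterministic automata of [5], whose transition degrees must be $0$ or $1$.

**Corollary D.** *For fuzzy automata over the product structure with degrees in $\{0\}\cup\{2^{-k}:k\ge0\}$, it is EXPSPACE-complete to decide whether there is a language-equivalent sequential fuzzy automaton, and likewise an unambiguous one. The equivalent automaton may use arbitrary degrees in $[0,1]$. Hardness holds for two letters and degrees in $\{0,\tfrac12,1\}$.*

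*Proof.* Apply $-\log_2$ to obtain a min-plus automaton with $f\ge0$. An equivalent sequential or unambiguous fuzzy automaton gives a real-weighted min-plus automaton of the same kind. By Lemma 5, there is then one with integer weights.

Conversely, take such an integer-weighted automaton and remove its useless states. Let $\varphi(s)$ be the least weight of an accepting continuation from state $s$. It is a finite integer because $f\ge0$. Add $\varphi(s')-\varphi(s)$ to each transition $s\to s'$, add $\varphi$ to the initial weights, and subtract $\varphi$ from the final weights. The function is unchanged and all weights become nonnegative, so $k\mapsto2^{-k}$ gives the required fuzzy automaton. Now apply Theorem A. ∎

Our proof uses the integrality of the input weights. It does not settle determinisability over the product structure for arbitrary rational degrees.
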